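# Cartier operators of abelian varieties, and the conjectures of Lam–Litt and Ogus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lam–Litt conjecture, for every initial condition, for the Picard–Fuchs equations of all families of curves, abelian varieties, K3 surfaces and cubic fourfolds. We also prove the analogue of Faltings' isogeny theorem for the linear crystalline Frobenii, and deduce that the Mumford–Tate conjecture implies Ogus's conjecture. This settles Ogus's conjecture, over every number field, for abelian varieties of dimension at most three and for powers of K3 surfaces. All these results come from a sharp lower bound for the average rank of a block of the Cartier operator.

## 1. Introduction

### 1.1. Integral solutions of Picard–Fuchs equations

Let $S$ be a smooth geometrically connected variety over a number field $K$, let $X\to S$ be smooth and projective, and let $s\in S(K)$. Choose étale coordinates $z$ centred at $s$ and a local frame of $H^w_{\rm dR}(X/S)$. The formal flat section through $v\in H^w_{\rm dR}(X_s)$ is $Y(z)v$, where
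$$Y(z)=\sum_\alpha Y_\alpha z^\alpha,\qquad Y_0=1 .$$

The section is *integral* if all the $Y_\alpha v$ have entries in one ring $\mathcal O_K[1/N]$. It is *$\omega(p)$-integral* if, for each $m$ and almost all primes $\mathfrak p\mid p$, the vectors $Y_\alpha v$ with $|\alpha|\le mp$ are $\mathfrak p$-integral. These notions do not depend on the choices.

Algebraic sections are integral by Eisenstein's theorem. Lam and Litt conjecture that, for any flat bundle, $\omega(p)$-integral flat sections are algebraic [LL, Conjecture 1.3.1]. Their conjecture refines one of André and Christol, and it implies the Grothendieck–Katz conjecture.

For Picard–Fuchs equations, Katz [Ka] treated the case in which all solutions are integral. For a single solution, the conjecture was known in the following cases:

* $v$ is a linear combination of cycle classes [LL, Theorem 1.3.3];
* the equation comes from a family of elliptic curves, or is a symmetric power of such an equation [LL, Theorem 4.1.1];
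* the fibres are K3 surfaces and $v$ lies in the Hodge line (Ren [Re]).

Call a motive in the sense of [An1] *of abelian type* if, over $\overline{\mathbb Q}$, it is a summand of a finite sum of motives $H^1(A)^{\otimes a}(b)$, with $A$ an abelian variety.

**Theorem A.** *Suppose that $H^w(X_s)$ is of abelian type. Then, for every $v\in H^w_{\rm dR}(X_s)$, the flat section through $v$ is algebraic if it is $\omega(p)$-integral.*

*For families of curves, abelian varieties, K3 surfaces or cubic fourfolds, the same holds over every finitely generated subring of $\mathbb C$. Thus the Lam–Litt conjecture holds in full for these Picard–Fuchs equations.*

The hypothesis concerns only one fibre. For example, it holds for any family of smooth hypersurfaces at a Fermat point.

### 1.2. Ogus's conjecture

A de Rham class over a number field is *absolute Tate* if it is fixed by the semilinear crystalline Frobenius $\varphi_{\mathfrak p}$ for almost all $\mathfrak p$. Ogus predicted in 1982 that such classes are Hodge classes [Og, Hope 4.11.3].

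He proved this for CM abelian varieties. For elliptic curves it follows from Serre–Tate theory, and for classes in $\operatorname{End}H^1_{\rm dR}$ it follows from Bost's algebraicity theorem [Bo].

The strongest further results are due to Tang [Ta]. She deduced the conjecture from the Mumford–Tate conjecture for abelian varieties over $\mathbb Q$ with connected $\ell$-adic monodromy. She also proved several cases over other fields, including simple abelian surfaces over Galois fields of odd degree, and simple abelian varieties of prime dimension with extra endomorphisms. The conjecture remained open for a generic abelian surface over an arbitrary number field.

Tang points out that a version of Bost's theorem for the *linear* Frobenii is missing. We prove it. Density always means natural density.

**Theorem B.** *Let $A$ be an abelian variety over a number field $K$. Suppose that $t\in\operatorname{End}_KH^1_{\rm dR}(A)$ commutes with $\varphi_{\mathfrak p}^{[K_{\mathfrak p}:\mathbb Q_p]}$ for a set of primes $\mathfrak p$ of density one. Then $t\in\operatorname{End}_K(A)\otimes K$.*

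**Theorem C.** *Let $A$ be an abelian variety over a number field that satisfies the Mumford–Tate conjecture. Then every absolute Tate class in $H^1_{\rm dR}(A)^{\otimes 2m}(m)$ is a Hodge class, for every $m$.*

*Consequently, Ogus's conjecture holds unconditionally for every product, over a number field, of abelian varieties of dimension at most $3$, geometrically simple abelian varieties of prime dimension, and K3 surfaces.*

Both conjectures remain open in general. Theorem A needs a fibre of abelian type, and Theorem C does not cover abelian varieties for which the Mumford–Tate conjecture is unknown.

### 1.3. The main estimate

For a real function $a$ defined on almost all primes of $K$, put
$$a[X]=\sum_{p\le X}\frac{\log p}{p}\sum_{\mathfrak p\mid p}\frac{[K_{\mathfrak p}:\mathbb Q_p]}{[K:\mathbb Q]}\,a_{\mathfrak p},\qquad \mu(a)=\liminf_{X\to\infty}\frac{a[X]}{\log X}.$$
The mean $\mu$ is monotone, superadditive and unchanged by finite extension of $K$, and $\mu(1)=1$.

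Let $C_{\mathfrak p}$ denote the Cartier operator $H^1_{\rm dR}\to H^0(\Omega^1)$ of the reduction of $A$ at $\mathfrak p$.

**Theorem D.** *Let $A/K$ be an abelian variety of dimension $g\geq1$. Let $V\subset H^1_{\rm dR}(A)$ and $U\subset\operatorname{Lie}A$ be subspaces. Assume that $V$ restricts injectively to every nonzero abelian subvariety of $A_{\overline{\mathbb Q}}$, after extension of scalars. Let $r_{\mathfrak p}$ be the rank of the pairing $\langle C_{\mathfrak p}v,u\rangle$ between the reductions of $V$ and $U$. Then*
$$\mu(r)\ \ge\ \frac{\dim V\cdot\dim U}{2g}.$$

Equality holds for a CM elliptic curve with $V=H^0(\Omega^1)$ and $U=\operatorname{Lie}A$.

### 1.4. Origin of the method

We start from Liu's proof that $p$-closed foliations defined by closed rational one-forms are algebraically integrable [Li, §3.1]. There the Cartier operator takes values in a fixed finite-dimensional space, whose linear algebra survives reduction. Cartier's identity then converts a linear condition on this operator into the vanishing of the $p$-curvature of an auxiliary connection, to which André's algebraicity theorem [An3] applies.

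We use the same mechanism, with the same unipotent connections. In our setting, however, the $p$-curvature vanishes only in some directions, and these vary with $\mathfrak p$. We therefore replace the algebraicity theorems of [CC, An3, Bo] by an interpolation determinant.

The weights and the row operation in §3.4 are modelled on OpenAI's proof that Landau–Siegel zeros do not exist. See [Ba1] for that proof, and [Ba2] for its refinements by Green, Kerr and Kominers. The change of variables in §3.4 goes back to the Chudnovskys [CC]. Lemma 2 is an interpolation estimate of the type due to Masser and Fischler [Fi]. Section 4 is an analogue of the tensor product theorem of Faltings–Wüstholz [FW], proved with the instability idea of Bogomolov and Ramanan–Ramanathan [RR].

## 2. Conventions and standard facts

We view $K$ inside $\mathbb C$, enlarge it when convenient, and discard finitely many primes. We write $\sigma_{\mathfrak p}$ for the Frobenius automorphism of $K_{\mathfrak p}$. If $K/\mathbb Q$ is Galois, Chebotarev's theorem shows that the indicator function of $\{\mathfrak p:\sigma_{\mathfrak p}=\sigma\}$ has mean $1/[K:\mathbb Q]$ for each $\sigma$.

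A finite-dimensional $K$-vector space $M$ has lattices $M_{\mathfrak p}\subset M\otimes K_{\mathfrak p}$, well defined for almost all $\mathfrak p$. We write $\overline M_{\mathfrak p}$ for their reductions. Inverting a nonzero minor gives the following principle.

**(R)** For almost all $\mathfrak p$, the kernel and the image of a given $K$-linear map are compatible with $M\mapsto M_{\mathfrak p}$ and with $M\mapsto\overline M_{\mathfrak p}$.

For de Rham cohomology, $M_{\mathfrak p}$ is crystalline cohomology. The operator $\varphi_{\mathfrak p}$ acts $\sigma_{\mathfrak p}$-linearly on all tensor constructions on $M\otimes K_{\mathfrak p}$. On endomorphisms it acts by conjugation.

**Cartier's identity.** Let $H=H^1_{\rm dR}(A)$ and $F=H^0(A,\Omega^1)=(\operatorname{Lie}A)^\vee$. Both $\varphi_{\mathfrak p}$ and $p\varphi_{\mathfrak p}^{-1}$ preserve $H_{\mathfrak p}$. The reduction of $p\varphi_{\mathfrak p}^{-1}$ is the $\sigma_{\mathfrak p}^{-1}$-linear operator $C_{\mathfrak p}:\overline H_{\mathfrak p}\to\overline F_{\mathfrak p}$ [Od].

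The space $H$ is also the space of invariant one-forms on the universal vector extension $E$ of $A$ [Cl]. Cartier's identity
$$(\iota_\xi C\eta)^p=\iota_{\xi^{[p]}}\eta-\xi^{p-1}(\iota_\xi\eta),$$
applied to invariant forms and vector fields on the reduction of $E$, gives
$$\langle v,\xi^{[p]}\rangle=\langle C_{\mathfrak p}v,\xi\rangle^p. \tag{1}$$

**Motives.** We use two facts.

**(M1)** Curves, abelian varieties, K3 surfaces, cubic fourfolds and Fermat hypersurfaces have motives of abelian type [An1, Théorème 0.6.3], [SK].

**(M2)** Every Hodge class on a motive of abelian type is motivated [An1, Théorème 0.6.2]. Motivated classes are built from algebraic classes and inverse Lefschetz operators. Hence their de Rham components are defined over $\overline{\mathbb Q}$ and are fixed by almost all $\varphi_{\mathfrak p}$.

## 3. Proof of Theorem D

Put $d=\dim V$ and $e=\dim U$. We may assume that both are positive. Put $n=g+d$ and $\rho=n/g>1$.

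### 3.1. The auxiliary group

The kernel $E_0$ of $E\to A$ is the vector group $F^\perp\subset H^\vee$. Define
$$G=(E\times V^\vee)\big/\{(x,x|_V):x\in E_0\}.$$
This is an extension of $A$ by the vector group $V^\vee$, of dimension $n$.

Let $W$ be the kernel of the map
$$\varpi:\operatorname{Lie}G\to V^\vee,\qquad(\xi,\lambda)\mapsto\lambda-\xi|_V .$$
It projects isomorphically onto $\operatorname{Lie}A$, and we use this to view $U$ inside $W$.

The $p$-th power operation vanishes on a vector group. So (1) gives $\varpi(u^{[p]})(v)=-\langle C_{\mathfrak p}v,u\rangle^p$ for $u\in\overline W_{\mathfrak p}$. Therefore
$$\{u\in\overline U_{\mathfrak p}:u^{[p]}\in\overline W_{\mathfrak p}\}\ \text{ is a subspace of dimension } e-r_{\mathfrak p}. \tag{2}$$

We use Serre's projective embedding of $G$ [Se]. Choose an effective ample divisor $\Theta\not\ni0$ on $A$. The projective completion of the affine bundle $G\to A$ carries an effective very ample divisor supported on the preimage of $\Theta$ and the divisor at infinity. Let $1=x_0,x_1,x_2,\dots$ be a basis of its sections. These functions have two properties.

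* They are regular over the affine open set $A^\circ=A\smallsetminus\Theta$.
* For each embedding $K\to\mathbb C$, we have $x_i\circ\exp=\theta_i/\theta_0$, where the $\theta_i$ are entire, $\theta_0(0)=1$, and $\log|\theta_i(z)|\le c(1+|z|^2)$.

Let $R_L$ be the span of the monomials of degree at most $L$ in the $x_i$. Then $\dim R_L\gg L^n$. We expand each $f\in R_L$ as a power series $f(\exp z)$ in $z\in W$. Orders of vanishing and leading forms refer to this series.

### 3.2. A zero estimate

**Lemma 1.** *For $L\geq1$, a nonzero $f\in R_L\otimes\mathbb C$ has order $O(L^\rho)$.*

*Proof.* Philippon's theorem [Ph, Théorème 2.1] says the following. If the order of $f$ exceeds $nT$, then there is a connected algebraic subgroup $G'\ne G_{\mathbb C}$ with
$$T^\tau\ll L^{\operatorname{codim}G'},\qquad\tau=\dim W/(W\cap\operatorname{Lie}G').$$
The implied constant depends only on the embedded group $G$. It therefore suffices to prove $\operatorname{codim}G'\le\rho\tau$.

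Let $B$ be the image of $G'$ in $A$. If $B=0$, then $\tau=g$ and the inequality is clear.

Suppose $B\neq0$. Let $G_B$ be the preimage of $B$ in $G$, and put $W_B=W\cap\operatorname{Lie}G_B$. We claim that $W_B+\operatorname{Lie}G'=\operatorname{Lie}G_B$.

The quotient $G_B/G'$ is a vector group. If the claim fails, there is thus a nonzero homomorphism $\chi:G_B\to\mathbb G_a$ with $d\chi(W_B)=0$. Pull it back along the surjection $E(B)\times V^\vee\to G_B$, where $E(B)$ is the universal vector extension of $B$. Since $\operatorname{Hom}(E(B),\mathbb G_a)=0$, the pullback is $(x,\lambda)\mapsto\lambda(v)$ for some $0\ne v\in V_{\mathbb C}$. The condition $d\chi(W_B)=0$ says that $v$ kills $\operatorname{Lie}E(B)$. This means $v|_B=0$, contrary to the hypothesis.

The claim gives $W+\operatorname{Lie}G'=\operatorname{Lie}G$, so $\tau=\operatorname{codim}G'$. ∎

### 3.3. Interpolation

**Lemma 2.** *There is a constant $c_3$ such that $R_L\to K[[z]]/(z)^{T+1}$ is surjective whenever $L\ge c_3T^{1/\rho}$.*

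*Proof.* We may work over $\mathbb C$. Let $\operatorname{In}_m(L)$ be the space of degree $m$ parts of those elements of $R_L$ that have order at least $m$. Clearly
$$\operatorname{In}_m(L)\cdot\operatorname{In}_{m'}(L')\subset\operatorname{In}_{m+m'}(L+L').\tag{3}$$

There is also a constant $c_1$ such that
$$\partial^\beta\operatorname{In}_m(L)\subset\operatorname{In}_{m-|\beta|}(c_1L)\qquad(|\beta|\le m).\tag{4}$$
To see this, write $x_i(a+b)=P_i(a,b)/P_0(a,b)$ near $(0,0)$, with $P_i\in R_{c_1}\otimes R_{c_1}$ and $P_0(0,0)=1$. Let $f\in R_L$ have leading form $Q$. Then $P_0^{\lfloor L\rfloor}f(a+b)$ lies in $R_{c_1L}\otimes R_{c_1L}$. At $a=\exp z$ and $b=\exp z'$, its leading form is $Q(z+z')$. Applying $\partial^\beta$ in $z'$ and setting $z'=0$ proves (4).

Take any $0\neq u\in W$, and choose linear coordinates with $u=(1,0,\dots,0)$. By Lemma 1,
$$\sum_m\dim\operatorname{In}_m(L)=\dim R_L\gg L^{\rho g},$$
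and only degrees $m=O(L^\rho)$ contribute. The number of monomials $z^\gamma$ of these degrees with $\gamma_1<\delta L^\rho$ is $O\big((\delta L^\rho+1)L^{\rho(g-1)}\big)$. Hence, for $\delta$ small and $L$ large, independently of $u$, some leading form contains a monomial $z^\gamma$ with $\gamma_1\ge\delta L^\rho$.

For $k\le\delta L^\rho$, apply (4) with $\beta=\gamma-(k,0,\dots,0)$. This gives an element of $\operatorname{In}_k(c_1L)$ that does not vanish at $u$. So there is a constant $c_2$ such that, for every $k\ge1$, the forms in $\operatorname{In}_k(c_2k^{1/\rho})$ have no common zero in $\mathbb P(W)$. A general choice of $g$ of them is then a regular sequence, and the ideal it generates contains all forms of degree greater than $g(k-1)$.

Choose $c_3$ with $c_2+c_3(1-1/g)^{1/\rho}\le c_3$. We show by induction that $\operatorname{In}_m(c_3m^{1/\rho})$ contains every form of degree $m$. This is clear for $m=0$. For $m\ge1$, take $k=\lceil m/g\rceil$. Then $m>g(k-1)$, so every form of degree $m$ is a sum of products of elements of $\operatorname{In}_k(c_2k^{1/\rho})$ with forms of degree $m-k\le(1-1/g)m$. Now (3) completes the induction, and the lemma follows. ∎

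### 3.4. The determinant

Choose a basis $\partial_1,\dots,\partial_g$ of $W$ whose first $e$ elements span $U$, with dual coordinates $z_i$. Fix an integer $h\ge1$. Implied constants and the finite set of excluded primes may depend on $h$. Give $z_i$ and $\partial_i$ weight $1$ for $i\le e$, and weight $h$ for $i>e$.

For large real $T$, let $I$ be the set of $\beta\in\mathbb N^g$ of weight at most $T$. Put
$$N=|I|,\qquad J=\sum_{\beta\in I}\beta_1,\qquad L=\lceil c_3T^{1/\rho}\rceil .$$
Comparison with integrals gives $J\sim NT/(g+1)$, and $\sum_I\beta_i\sim J/h$ for $i>e$. Thus, for large $T$,
$$\sum_{\beta\in I}|\beta|\le(e+g/h)J .$$

By Lemma 2, there are monomials $f_1,\dots,f_N$ of degree at most $L$ in the $x_i$ such that
$$\Delta=\det\big((\partial^\beta f_j)(0)\big)_{\beta\in I,\ j\le N}\in K^\times .$$
We estimate $\Delta$ at every place, normalizing $\operatorname{ord}_{\mathfrak p}(p)=1$.

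**Archimedean places.** Multiplication by $\theta_0^L$ is unitriangular on power series modulo terms of weight greater than $T$. So we may replace $f_j$ by the entire function $\theta_0^Lf_j$ without changing $\Delta$. On the polydisc of radius $(T/L)^{1/2}$, this function is bounded by $\exp O(T)$. Cauchy's inequality and $\beta!\le T^{|\beta|}$ bound the entries of row $\beta$ by $(TL)^{|\beta|/2}\exp O(T)$. For every complex embedding of $K$ we obtain
$$\log|\Delta|\le\tfrac12(e+g/h)\,J\log(TL)+O(J).\tag{5}$$

**Excluded primes.** At any fixed $\mathfrak p$, the series $x_i(\exp z)$ converge near $0$. Hence $\operatorname{ord}_{\mathfrak p}\Delta\ge-O(J)$.

At the remaining primes we may assume that $p>h$, that $\mathfrak p$ is unramified, and that all the data extend to a smooth model of $G$ over $\mathcal O_{\mathfrak p}$. The $f_j$ then lie in the local ring of this model at the origin of the special fibre, and the $\partial_i$ preserve that ring. In particular $\operatorname{ord}_{\mathfrak p}\Delta\ge0$.

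**First divisibility.** We claim that
$$\operatorname{ord}_{\mathfrak p}\Delta\ge(e-r_{\mathfrak p})(J/p-N).\tag{6}$$

Changing $\partial_1,\dots,\partial_e$ by a matrix in $\mathrm{GL}_e(\mathcal O_{\mathfrak p})$ multiplies $\Delta$ by a unit. By (2), we may therefore assume that for each $i\le e-r_{\mathfrak p}$ there is $u_i\in W_{\mathfrak p}$ such that $\partial_i^p-u_i$ maps the local ring into $p$ times itself.

For these $i$, replace the factor $\partial_i^{\beta_i}$ in each row by
$$(\partial_i^p-u_i)^{\lfloor\beta_i/p\rfloor}\ \partial_i^{\,\beta_i-p\lfloor\beta_i/p\rfloor}.$$
Each $u_i$ has weight at most $h<p$. So this change of rows is unitriangular and preserves $\Delta$. The new row $\beta$ has valuation at least $\sum_{i\le e-r_{\mathfrak p}}\lfloor\beta_i/p\rfloor$. Summing over $\beta\in I$ proves (6).

**Second divisibility.** We claim that, uniformly in $\mathfrak p$,
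$$\operatorname{ord}_{\mathfrak p}\Delta\ge e(J/p-N)-O\Big(NL\,\frac{\log T}{\log p}\Big).\tag{7}$$

Fix $t_1,\dots,t_g\in\mathcal O(A^\circ)$ with $t_i(\exp z)\equiv z_i\pmod{(z)^{h+1}}$. For almost all $\mathfrak p$, these are formal coordinates along the zero section of the model of $A$. The series $t^\beta$ equals $z^\beta$ plus terms of higher weight. Hence $\Delta/\prod_{\beta\in I}\beta!$ is the determinant of the coefficients of the $t^\beta$, $\beta\in I$, in the $f_j$.

Trivialize the torsor $G$ over $A^\circ$, with fibre coordinates $y_1,\dots,y_d$ vanishing at $0$. The invariant form $\varpi$ has components $dy_k-\eta_k$, where the $\eta_k$ are regular one-forms on $A^\circ$. Thus $dy_k=\eta_k$ along $\exp W$.

For almost all $\mathfrak p$, the $\eta_k$ have $\mathfrak p$-integral expansions in $t$. So the coefficients of $y_k$ in degree at most $T$ have valuation at least $-\log T/\log p$. Each $x_i$ is a fixed polynomial in the $y_k$ with coefficients in $\mathcal O(A^\circ)$, and these coefficients also have integral expansions for almost all $\mathfrak p$. Hence the coefficients of $f_j$ in degree at most $T$ have valuation at least $-O(L\log T/\log p)$.

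Since $\operatorname{ord}_p\beta!\ge\sum_{i\le e}\lfloor\beta_i/p\rfloor$, we obtain (7).

**Conclusion.** Put $\kappa=1-1/\rho=d/n$, so that $T/L\asymp T^\kappa$. Apply the product formula to $\Delta$, using (7) for $p\le T/L$ and (6) for $T/L<p\le T$. By Chebyshev's estimates, the error terms contribute
$$O\Big(N\sum_{p\le T}\log p+NL\,\pi(T/L)\log T\Big)=O(NT)=O(J).$$
After division by $J$, Mertens' theorem and (5) give
$$e\log T-\big(r[T]-r[T/L]\big)\le\tfrac12(e+g/h)\log(TL)+O(1).$$
Since $L\le T$, it follows that
$$r[T]-r[T^\kappa]\ge(e\kappa/2-g/h)\log T-O(1).$$

Sum this inequality over $T=X,X^\kappa,X^{\kappa^2},\dots$, stopping after $O(\log\log X)$ terms, when $T$ becomes bounded. We get
$$\mu(r)\ge\frac{e\kappa/2-g/h}{1-\kappa}.$$
Let $h\to\infty$. Since $\kappa/(1-\kappa)=d/g$, Theorem D follows. ∎

## 4. An inequality for motives of abelian type

Let $M$ be the de Rham realization of a motive of abelian type. For $0\ne x\in M$, define
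$$\ell_{\mathfrak p}(x)=\min\{j\in\mathbb Z:\ p^jx\in\varphi_{\mathfrak p}(M_{\mathfrak p})\}.$$
Thus $\varphi_{\mathfrak p}^{-1}x$ is $p^{-\ell_{\mathfrak p}(x)}$ times a primitive vector. In particular, $\ell_{\mathfrak p}(x\otimes y)=\ell_{\mathfrak p}(x)+\ell_{\mathfrak p}(y)$.

**Proposition 3.** *If $M$ is pure of weight $w$, then $\mu(\ell(x))\ge w/2$ for every $0\neq x\in M$.*

Call a nonzero alternating tensor $v_1\wedge\dots\wedge v_d\in H^{\otimes d}$ a *Plücker vector*.

**Lemma 4.** *Let $H$ be a finite-dimensional vector space over $\overline{\mathbb Q}$, and let $0\ne x\in H^{\otimes w}$. There are $k\ge1$ and $\pi\in\overline{\mathbb Q}[\mathfrak S_{kw}]$ such that $\pi x^{\otimes k}$ is a tensor product of Plücker vectors.*

*Proof.* Write $V_\lambda$ for the irreducible representation of $\mathrm{GL}(H)$ with highest weight $\lambda$. Consider the points $\lambda/k$ such that $x^{\otimes k}$ has a nonzero component of type $V_\lambda$. They are the rational points of a rational polytope, the moment polytope of the orbit closure of $[x]$ [Br]. Choose such a point of least Euclidean norm, and let $0\neq y\in V_\lambda$ be an equivariant image of $x^{\otimes k}$.

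Apart from the single copy of $V_{j\lambda}$, every constituent $V_\nu$ of $V_\lambda^{\otimes j}$ has $\|\nu\|<j\|\lambda\|$. By minimality, $y^{\otimes j}\in V_{j\lambda}$ for all $j$. This copy of $V_{j\lambda}$ is spanned by the $j$-th powers of the points in the closed cone of highest weight vectors. So $y$ satisfies every homogeneous equation of that cone. It is therefore a highest weight vector for some Borel subgroup.

The standard embedding
$$V_\lambda\subset\bigotimes_i\big(\textstyle\bigwedge^iH\big)^{\otimes(\lambda_i-\lambda_{i+1})}\subset H^{\otimes kw}$$
takes $y$ to a tensor product of Plücker vectors. By Schur–Weyl duality, the resulting equivariant endomorphism of $H^{\otimes kw}$ comes from $\overline{\mathbb Q}[\mathfrak S_{kw}]$. ∎

*Proof of Proposition 3.* Some morphism of motives $M\to H^{\otimes a}(b)$, with $H=H^1_{\rm dR}(A)$ and $a-2b=w$, does not kill $x$. For almost all $\mathfrak p$ it is integral and commutes with $\varphi_{\mathfrak p}$, so it does not increase $\ell_{\mathfrak p}$. Twisting by $b$ lowers both sides of the desired inequality by $b$. We may therefore assume $M=H^{\otimes w}$.

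Take $k$ and $\pi$ as in Lemma 4, enlarging $K$. Permutations commute with $\varphi_{\mathfrak p}$, and the coefficients of $\pi$ are integral at almost all $\mathfrak p$. Hence $\ell_{\mathfrak p}(\pi x^{\otimes k})\le k\,\ell_{\mathfrak p}(x)$. By the additivity of $\ell_{\mathfrak p}$, it remains to treat the Plücker vector $x$ of a subspace $V\subset H$.

Let $r_{\mathfrak p}(V)$ be the rank of $C_{\mathfrak p}$ on $\overline V_{\mathfrak p}$. The lattice $\varphi_{\mathfrak p}^{-1}V_{\mathfrak p}$ contains $H_{\mathfrak p}\cap\varphi_{\mathfrak p}^{-1}(V\otimes K_{\mathfrak p})$. The quotient is the image of $\varphi_{\mathfrak p}^{-1}V_{\mathfrak p}$ in $p^{-1}H_{\mathfrak p}/H_{\mathfrak p}$, which has length $r_{\mathfrak p}(V)$. Thus $\ell_{\mathfrak p}(x)=r_{\mathfrak p}(V)$, and we must show that
$$\mu(r(V))\ge\tfrac12\dim V .$$

If $A$ is geometrically simple, this is Theorem D with $U=\operatorname{Lie}A$. In general, decompose $A$ up to isogeny and use induction on the number of factors. For a decomposition $H=H_1\oplus H_2$ arising in this way, (R) gives
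$$r_{\mathfrak p}(V)\ge r_{\mathfrak p}(V\cap H_1)+r_{\mathfrak p}(\operatorname{pr}_2V)$$
for almost all $\mathfrak p$. This completes the induction. ∎

## 5. Proof of Theorem A

Put $M=H^w_{\rm dR}(X_s)$ and $M_B=H^w(X_s(\mathbb C),\mathbb Q)$. Choose the local frame to be adapted to the Hodge filtration. Suppose that $v\ne0$ and that $Y(z)v$ is $\omega(p)$-integral. The Gauss–Manin connection has regular singularities, so it suffices to show that $v$ has a finite monodromy orbit.

**Step 1: the monodromy algebra.** Let $\mathcal A_B\subset\operatorname{End}M_B$ be the $\mathbb Q$-span of the monodromy group. By Deligne's semisimplicity theorem and the theorem of the fixed part [De, §4], the algebra $\mathcal A_B$ is semisimple and its commutant is a Hodge substructure. So $\mathcal A_B$, being its own double commutant, is a Hodge substructure of weight $0$. The Mumford–Tate group is connected, so it acts trivially on the centre $Z$ of $\mathcal A_B$.

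Apply (M2) and enlarge $K$. Then $\mathcal A_B$ comes from a motive of abelian type, whose de Rham realization is a subalgebra $\mathcal A\subset\operatorname{End}_KM$. Almost all $\varphi_{\mathfrak p}$ preserve $\mathcal A\otimes K_{\mathfrak p}$ and fix $Z$.

We also assume that $K/\mathbb Q$ is Galois and splits $Z$. Then $\mathcal A=\prod_\tau\mathcal A_\tau$ is a product of simple algebras indexed by the homomorphisms $\tau:Z\to K$. By semilinearity, $\varphi_{\mathfrak p}$ carries the factor indexed by $\tau$ to the factor indexed by $\sigma_{\mathfrak p}\tau$.

**Step 2: finitely many Taylor coefficients suffice.** A complex linear form that kills all the $Y_\alpha$ kills $Y(z)$, and hence all its analytic continuations. The frame is defined on a Zariski open set, whose fundamental group surjects onto $\pi_1(S(\mathbb C),s)$. So the form kills every monodromy matrix. Therefore, for some $m$,
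$$\mathcal A\subset\sum_{|\alpha|\le m}K\,Y_\alpha .$$
By (R), $\mathcal A_{\mathfrak p}\subset\sum_{|\alpha|\le m}\mathcal O_{\mathfrak p}Y_\alpha$ for almost all $\mathfrak p$.

**Step 3: the Frobenius structure.** Let $\Phi(z)$ be the matrix of the Frobenius on $H^w_{\rm dR}(X/S)$ over $\mathcal O_{\mathfrak p}[[z]]$, for the lift $z_i\mapsto z_i^p$. Then $\varphi_{\mathfrak p}=\Phi(0)\sigma_{\mathfrak p}$, and horizontality gives
$$\Phi(z)\,Y^{\sigma_{\mathfrak p}}(z^p)=Y(z)\,\Phi(0).$$

For almost all $\mathfrak p$, the relative cohomology is a Fontaine–Laffaille module [Fa, Theorem 6.2]. In particular,
$$\Phi(z)=\Phi_1(z)P,\qquad\Phi_1\in\mathrm{GL}(\mathcal O_{\mathfrak p}[[z]]),\qquad P=\operatorname{diag}(p^{a_j}),\tag{8}$$
where $a_j$ is the Hodge level of the $j$-th frame vector. It follows that
$$\Phi_1(0)\,\Phi_1(z)^{-1}\,Y(z)v=\sum_\alpha\varphi_{\mathfrak p}(Y_\alpha)v\ z^{p\alpha}.$$

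For almost all $\mathfrak p$, the left side is integral up to degree $mp$. Hence $\varphi_{\mathfrak p}(Y_\alpha)v\in M_{\mathfrak p}$ for $|\alpha|\le m$. Together with Step 2 and (R), this gives
$$\varphi_{\mathfrak p}(\mathcal A_{\mathfrak p})v\ \subset\ M_{\mathfrak p}\cap(\mathcal Av\otimes K_{\mathfrak p})=\mathcal A_{\mathfrak p}v.\tag{9}$$

**Step 4: the inclusion (9) is usually an equality.** Let $\lambda_{\mathfrak p}\ge0$ be the length of the cokernel of (9), and put $q=\dim\mathcal Av$. Let $x\in\bigwedge^q\mathcal A^\vee$ be the pullback of a nonzero top form on $\mathcal Av$ under $a\mapsto av$.

For almost all $\mathfrak p$, the values of $x$ on $\bigwedge^q\mathcal A_{\mathfrak p}$ generate $\mathcal O_{\mathfrak p}$. Its values on $\bigwedge^q\varphi_{\mathfrak p}(\mathcal A_{\mathfrak p})$ then generate $p^{\lambda_{\mathfrak p}}\mathcal O_{\mathfrak p}$. So $\ell_{\mathfrak p}(x)=-\lambda_{\mathfrak p}$.

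The motive $\bigwedge^q\mathcal A^\vee$ has weight $0$, so Proposition 3 gives $\mu(-\lambda)\ge0$. Since $\lambda\ge0$, we get $\lambda[X]=o(\log X)$. By Chebotarev's theorem, every element of $\operatorname{Gal}(K/\mathbb Q)$ therefore equals $\sigma_{\mathfrak p}$ for infinitely many $\mathfrak p$ with $\lambda_{\mathfrak p}=0$.

**Step 5: finiteness of the monodromy.** Fix $\tau$ with $\mathcal A_\tau v\ne0$, and fix $\sigma\in\operatorname{Gal}(K/\mathbb Q)$. Take a large prime $\mathfrak p$ with $\lambda_{\mathfrak p}=0$ and $\sigma_{\mathfrak p}=\sigma^{-1}$.

The lattice $\mathcal A_{\mathfrak p}v=\varphi_{\mathfrak p}(\mathcal A_{\mathfrak p})v$ is stable under the ring $\varphi_{\mathfrak p}(\mathcal A_{\mathfrak p})$. The simple algebra $\mathcal A_\tau$ acts faithfully on $\mathcal Av$. By (R), the elements of $\mathcal A_\tau\otimes K_{\mathfrak p}$ that preserve this lattice are exactly those of $\mathcal A_{\tau,\mathfrak p}$. Therefore
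$$\varphi_{\mathfrak p}(\mathcal A_{\sigma\tau,\mathfrak p})\subset\mathcal A_{\tau,\mathfrak p}\subset\operatorname{End}M_{\mathfrak p}.$$

By (8), the matrix $Pb^{\sigma_{\mathfrak p}}P^{-1}$ is then integral for every $b\in\mathcal A_{\sigma\tau,\mathfrak p}$. So $p$ divides the entry $b_{ij}$ whenever $a_i<a_j$. As this holds for infinitely many $\mathfrak p$, the algebra $\mathcal A_{\sigma\tau}$ preserves the Hodge filtration.

As $\sigma$ varies, the $\mathcal A_{\sigma\tau}$ span the complexification of a simple factor $\mathcal A'$ of $\mathcal A_B$. The elements of $\mathcal A'$ are rational and preserve the Hodge filtration, so they have type $(0,0)$. On $\mathcal A'M_B$, the monodromy therefore commutes with the Weil operator. It also preserves a polarization and a lattice, so it is finite there. Since $v$ lies in the complex span of these subspaces $\mathcal A'M_B$, its orbit is finite. This proves the first assertion.

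**Step 6: finitely generated rings.** Let one of the listed families, together with $s$ and $v$, be defined over a finitely generated ring $R\subset\mathbb C$. Here $\omega(p)$-integrality means that, for each $m$ and almost all $p$, the $Y_\alpha v$ with $|\alpha|\le mp$ have entries in $R\otimes\mathbb Z_{(p)}$.

After localizing $R$, the space $\Omega=\operatorname{Hom}(R,\mathbb C)$ is a manifold, and $S(\mathbb C)\to\Omega$ is a topological fibre bundle with section $s$. The vectors with finite orbit under the monodromy of the fibres then form a local subsystem over $\Omega$.

Every specialization $R\to\overline{\mathbb Q}$ preserves $\omega(p)$-integrality. By (M1) and Steps 1–5, $v$ lies in this subsystem at all algebraic points of $\Omega$. These points are dense, so $v$ lies in it everywhere. ∎

## 6. Linear relations, and the proof of Theorem B

Assume that $K/\mathbb Q$ is Galois and that all endomorphisms of $A$ are defined over $K$. Let $\mathcal C$ be the commutant of the semisimple algebra $\operatorname{End}(A)\otimes K$ in $\operatorname{End}_KH$. Put
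$$\mathcal C^+=\{c\in\mathcal C:cH\subset F\},\qquad\mathcal C^-=\{c\in\mathcal C:cF=0\}.$$

At almost every prime of degree one, $C_{\mathfrak p}$ is linear and lies in the reduction of $\mathcal C^+$. The next result says that these operators satisfy no further linear relation. It is an analogue of Wüstholz's theorem on linear relations between periods.

**Proposition 5.** *Let $\Sigma$ be a set of degree one primes, of density one. If a linear form $\Lambda$ on $\operatorname{End}_KH$ satisfies $\Lambda(C_{\mathfrak p})=0$ modulo $\mathfrak p$ for all $\mathfrak p\in\Sigma$, then $\Lambda(\mathcal C^+)=0$.*

*Proof.* On $\operatorname{Hom}(H,F)$, write $\Lambda(c)=\sum_{j=1}^k\langle cv_j,u_j\rangle$, with $v_j\in H$ and $u_j\in\operatorname{Lie}A$.

Let $(a_i)$ and $(b_i)$ be bases of $K/\mathbb Q$ that are dual for the trace form. Then $\sum_i\sigma(a_i)b_i$ equals $1$ for $\sigma=1$ and vanishes for every other $\sigma\in\operatorname{Gal}(K/\mathbb Q)$.

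On $A'=A^{k[K:\mathbb Q]}$, consider the class $v'=(a_iv_j)_{i,j}$ and the tangent vector $u'=(b_iu_j)_{i,j}$. For almost all $\mathfrak p$, semilinearity gives
$$\langle C_{\mathfrak p}v',u'\rangle=\Big(\sum_i\sigma_{\mathfrak p}^{-1}(a_i)b_i\Big)\sum_j\langle C_{\mathfrak p}v_j,u_j\rangle .$$
The first factor vanishes if $\sigma_{\mathfrak p}\ne1$, and the second vanishes if $\mathfrak p\in\Sigma$. So the set of primes with $\langle C_{\mathfrak p}v',u'\rangle\neq0$ has mean zero.

Let $B$ be the largest abelian subvariety of $A'$ on which $v'$ restricts to zero. It exists because this property is stable under sums. Put $Q=A'/B$. Then $v'$ lies in $H^1_{\rm dR}(Q)\subset H^1_{\rm dR}(A')$, and its restriction to every nonzero abelian subvariety of $Q$ is nonzero. By Theorem D with $V=Kv'$, the image of $u'$ in $\operatorname{Lie}Q$ must vanish.

The subspace $H^1_{\rm dR}(Q)$ is the image of an endomorphism of $A'$, so it is stable under the diagonal action of $\mathcal C$. For $c\in\mathcal C^+$, the class $cv'$ is therefore a regular one-form on $Q$. Thus $\Lambda(c)=\langle cv',u'\rangle=0$. ∎

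*Proof of Theorem B.* Primes of degree one have density one, so the hypothesis persists under finite extension of $K$. First suppose that $K$ is as above.

Let $\dagger$ denote the adjoint with respect to a polarization. At primes of degree one we have $\varphi_{\mathfrak p}^\dagger=p\varphi_{\mathfrak p}^{-1}$. Hence both $t$ and $t^\dagger$ commute with $C_{\mathfrak p}$ on a set of density one. Applying Proposition 5 to the entries of the commutators, we see that both commute with $\mathcal C^+$.

The involution $\dagger$ preserves $\mathcal C$, and $F$ is Lagrangian. So $(\mathcal C^+)^\dagger=\mathcal C^-$, and $t$ commutes with $\mathcal C^-$ as well.

By semisimplicity, there is a projector $\epsilon\in\mathcal C$ onto $F$. If $c\in\mathcal C$ preserves $F$, then $c=c\epsilon+c(1-\epsilon)$ lies in $\mathcal C^++\mathcal C^-$. Thus $t$ commutes with the stabilizer of $F$ in the connected algebraic group $\mathcal C^\times$.

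Over $\overline{\mathbb Q}$ we have $\mathcal C^\times=\prod_j\mathrm{GL}(M_j)$. Since $F$ is an $\operatorname{End}(A)$-submodule, its stabilizer is a product of stabilizers of subspaces of the $M_j$. It is therefore parabolic. The map $c\mapsto ctc^{-1}$ factors through a complete connected variety, so it is constant. Hence $t$ commutes with $\mathcal C$, and the double commutant theorem gives $t\in\operatorname{End}(A)\otimes K$.

For general $K$, we have shown that $t\in\operatorname{End}_{K'}(A)\otimes K'$ for a finite Galois extension $K'$ of $K$. On this space $\varphi_{\mathfrak p'}$ acts as $1\otimes\sigma_{\mathfrak p'}$. The primes $\mathfrak p'$ above the given degree one primes of $K$ realize all of $\operatorname{Gal}(K'/K)$, by Chebotarev's theorem. So $t\in\operatorname{End}_{K'}(A)\otimes K$. Being defined over $K$, it lies in $\operatorname{End}_K(A)\otimes K$. ∎

## 7. Proof of Theorem C

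A polarization identifies $H^{\otimes2m}(m)$ with $(\operatorname{End}H)^{\otimes m}$. Let $x$ be an absolute Tate class in this space.

By (M2), after enlarging $K$, the Hodge tensors define a connected reductive $K$-subgroup $\mathbf M\subset\mathrm{GL}(H)$. Its complexification is that of the Mumford–Tate group, and it contains $\varphi_{\mathfrak p}$ for almost all $\mathfrak p$ of degree one. Let $\Gamma$ be the identity component of the stabilizer of $x$ in $\mathbf M$.

**The group $\Gamma$ has maximal rank.** We use Serre's theorem on Frobenius tori [Ch, §3], [LP]. It says that, after enlarging $K$, the Frobenius at $\mathfrak p$ generates a Zariski dense subgroup of a maximal torus of the $\ell$-adic monodromy group, for all $\mathfrak p$ in a set $\Sigma$ of density one. We may assume that $\Sigma$ consists of primes of degree one.

For $\mathfrak p\in\Sigma$, the operator $\varphi_{\mathfrak p}$ is induced by the Frobenius endomorphism of the reduction. It is thus semisimple, and it has the same characteristic polynomial as the $\ell$-adic Frobenius [KM]. So the Zariski closure of the group it generates is a torus. By the Mumford–Tate conjecture, this torus has dimension $\operatorname{rank}\mathbf M$. For almost all $\mathfrak p\in\Sigma$ it fixes $x$, so it lies in $\Gamma$. Hence $\Gamma$ has maximal rank and contains these $\varphi_{\mathfrak p}$.

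**The group $\Gamma$ is reductive.** Choose a maximal torus of $\Gamma_{\overline{\mathbb Q}}$. If a root vector of $\mathbf M$ kills $x$, then $x$ is a highest weight vector of weight zero for the corresponding $\mathfrak{sl}_2$. The opposite root vector then kills $x$ too. So the set of roots of $\Gamma$ is symmetric, and $\Gamma$ is reductive.

**The group $\Gamma$ equals $\mathbf M$.** By the theorem of Borel and de Siebenthal [BdS], a connected reductive subgroup of maximal rank, in characteristic zero, is the identity component of the centralizer of its centre.

Every $\overline{\mathbb Q}$-point of the centre of $\Gamma$ commutes with $\varphi_{\mathfrak p}$ for almost all $\mathfrak p\in\Sigma$. By Theorem B over a finite extension of $K$, it lies in $\operatorname{End}(A_{\overline{\mathbb Q}})\otimes\overline{\mathbb Q}$. It therefore commutes with $\mathbf M$. Thus $\Gamma=\mathbf M$.

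It follows that $x=\sum c_ih_i$, where the $h_i$ form a $\mathbb Q$-basis of the Hodge classes and, after enlarging $K$, the $c_i$ lie in $K$. Both $x$ and the $h_i$ are absolute Tate, so $\sigma_{\mathfrak p}(c_i)=c_i$ for almost all $\mathfrak p$. By Chebotarev's theorem, $c_i\in\mathbb Q$. This proves the first assertion.

**The unconditional cases.** The Mumford–Tate conjecture is known for elliptic curves and for geometrically simple abelian varieties of prime dimension, by work of Serre, Ribet, Chi and Tankeev; see [Ch, Pi]. It passes to products by Commelin's theorem [Co]. In particular, it holds in dimension at most $3$.

The motive of a K3 surface lies in the tensor category generated by its Kuga–Satake variety, and the surface satisfies the Mumford–Tate conjecture [An2]. The Mumford–Tate group of the Kuga–Satake variety is an extension of that of $H^2(1)$ by the scalars. Its connected $\ell$-adic monodromy group is a subgroup that surjects onto the quotient, and it contains the scalars by Bogomolov's theorem. So the Kuga–Satake variety satisfies the Mumford–Tate conjecture as well.

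The cohomology of any product in Theorem C is therefore a summand of a sum of twisted tensor powers of $H^1(A)$, for a single $A$ satisfying the Mumford–Tate conjecture. Morphisms of motives preserve both absolute Tate classes and Hodge classes. The second assertion now follows from the first. ∎
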